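# Complete intersections and Eckardt points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotically optimal lower bound for the stability threshold of every smooth complete intersection of hypersurfaces of large degree, in any codimension. In particular, a smooth Fano complete intersection of any index and codimension is Kähler–Einstein once its degrees exceed a constant multiple of the logarithm of its dimension.

We work over $\mathbb C$.

## 1. Introduction

Let $X\subset\mathbb P^{n+c-1}$ be a smooth complete intersection of dimension $n-1$, given by forms $f_1,\dots,f_c$ of degrees $d_j\ge2$. Let $H$ be its hyperplane class, and put
$$a_j=d_j-1,\qquad E=\sum a_j,\qquad d=\prod d_j,\qquad I=n-E .$$
Then $-K_X\sim IH$. If $I>0$, then $X$ is a Fano variety of index $I$.

Cheltsov and Shramov [CS] classified the weighted del Pezzo hypersurfaces to which Tian's criterion for Kähler–Einstein metrics might apply, and pointed out that existence was not understood for larger index. The same difficulty arises here. Tian's criterion says nothing for $I\ge2$, since $\mathrm{lct}(X)\le 1/I$, and the Bishop and Lichnerowicz obstructions vanish.

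**Conjecture 1.1** (see [CDG]). Every smooth Fano complete intersection admits a Kähler–Einstein metric.

To our knowledge, the main known cases are as follows.

**Theorem 1.2.** Conjecture 1.1 holds if

- $X$ is general [CDG];
- $c=1$, and either $I\le2$ or $\dim X\ge I^3$ [Fu2, AZ1, AZ2];
- $c=1$, and either $d\le4$ or $\dim X\le2d$ (see [LX] and the works on cubics cited there);
- $I=1$ and $\dim X\ge10c$ [Zh], or $I=1$ and $X$ is a hypersurface in a quadric [Hu];
- $X$ is an intersection of two quadrics [AGP].

Thus, in codimension at least three, the results that cover every smooth member require index one.

**Definition 1.3** ([FO, BJ]). For a divisorial valuation $v$ over $X$, let $A(v)$ be its log discrepancy, and put
$$S(v)=\frac1d\int_0^\infty\mathrm{vol}(H-tv)\,dt .$$
The stability threshold is $\delta(X,H)=\inf_v A(v)/S(v)$.

A Fano variety $X$ as above is K-stable if $A(v)>I\,S(v)$ for every $v$ [Fu1, Li]. It then has a Kähler–Einstein metric [CDS, Ti]. Our main result does not require $X$ to be Fano.

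**Theorem 1.4.** Let $0<\tau\le1$ and $\nu=n-\tau E>0$. Suppose that
$$a_j\ge\frac{64}{\tau}\ \text{ for every } j,\qquad \frac Ec\ge\frac{10^6}{\tau^2}\log\frac{8n}{\tau E}.$$
Then $nS(v)<(1+E/\nu)A(v)$ for every divisorial valuation $v$. In particular,
$$\delta(X,H)\ge\frac{n\nu}{\nu+E}.$$

Taking $\tau=1$, we obtain the following.

**Corollary 1.5.** Suppose that $X$ is Fano, that all $d_j\ge65$, and that $E/c\ge10^6\log(8n/E)$. Then $X$ is K-stable and Kähler–Einstein, and the link of the cone over $X$ is Sasaki–Einstein. This applies, in any codimension,

- for every index, if all $d_j>1+10^6\log(8n)$;
- for $I\le(1-\epsilon)n$, if all $d_j>1+10^6\log(8/\epsilon)$.

The number $\nu$ in Theorem 1.4 cannot be replaced by anything larger than $n-1$.

**Example 1.6.** Suppose that $c<n$. Put $f_j=x_0^{a_j}y_j+F_j(x_1,\dots,x_{n-1},y_1,\dots,y_c)$ with $F_j$ general. Then $X$ is smooth, and $P=(1:0:\dots:0)$ is a generalized Eckardt point. For $v=\mathrm{ord}_P$ we have $v(x_i)=1$ for $i\geq 1$, and $v(y_j)=d_j$. The initial forms of the $f_j$ for these weights form a regular sequence. The bigraded Hilbert series then gives $nS(v)\ge n-1+E$, while $A(v)=n-1$. Hence
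$$\delta(X,H)\le\frac{n(n-1)}{n-1+E}.$$

Letting $\tau$ tend to zero, we can determine the worst threshold in the Fano, Calabi–Yau and general type cases at once.

**Corollary 1.7.** Suppose that $\min d_j\to\infty$, while $E/n$ stays in a compact subset of $(0,\infty)$. Then the infimum of $\delta(X,H)$ over all smooth $X$ of the given multidegree is $(1+o(1))\,n^2/(n+E)$.

We do not prove Conjecture 1.1 in full. Our method gives nothing for small degrees, and the constants are not optimized.

Theorem 1.4 is derived in Section 2 from a technical inequality for the base loci of $v$. That inequality is proved in Section 5, by degenerating $X$ to its tangent spaces along a base locus. Sections 3 and 4 study this degeneration.

Several ingredients come from earlier work. Bases adapted to two filtrations are used as in [AZ1]. The numbers $m_j$ below are analogues of the successive minima of S. Zhang [Zg]. Producing sections from an isolated log canonical centre follows Angehrn and Siu (see [La, §10.4]). Resolving tensors on a complete intersection by Koszul complexes is the method of [BR].

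## 2. Technical result

From now on we assume the hypotheses of Theorem 1.4. Let $R=\bigoplus R_q$ be the homogeneous coordinate ring of $X$, and put $\widehat X=\mathrm{Spec}\,R$. Fix a positive multiple $v$ of a divisorial valuation, and write $A=A(v)$ and $S=S(v)$.

For $m\in\mathbb R$, define a valuation on $R$ by
$$w_m\Big(\sum g_q\Big)=\min_q\big(v(g_q)-mq\big).$$
Let $\mathrm{Bs}(m)\subset\widehat X$ be the common zero set of all forms $g$ with $w_m(g)>0$. These cones increase with $m$, and $\mathrm{Bs}(m)=\bigcap_{\mu>m}\mathrm{Bs}(\mu)$.

**Definition 2.1.** For $1\le j\le n$, put $m_j=\min\{m\mid\dim\mathrm{Bs}(m)\ge j\}$. Thus $0=m_1\le\dots\le m_n$. For $k<n$ and $0\le m\le m_{k+1}$, put
$$G_k(m)=\Big(\frac1d\prod_{j>k}(m_j-m)\Big)^{1/(n-k)}.$$

**Theorem 2.2.** Let $k$ be an integer with $\tau E/4\le k\le n/2$. Put
$$\gamma=\frac{4000c}{\tau k}<1,\qquad \varepsilon=\gamma(2-\gamma),\qquad m=m_k .$$
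Then
$$(1-\varepsilon)n(S-m)-\varepsilon\sum_{j\le k}(m-m_j)+\varepsilon(n-k)2^{-k/(n-k)}G_k(m)\le A-Im .$$

We also need a consequence of Bézout's theorem.

**Lemma 2.3.** Let $0<G<G_k(m)$. There are $N>0$ and an ideal $\mathfrak a$ generated by forms with $w_m\ge N$ that have the following property. Let $\ell_1,\dots,\ell_k$ be general linear forms, let $P\in\mathrm{Bs}(m)$, and let $L\subset\widehat X$ be given by $\ell_i=\ell_i(P)$. Then $\mathfrak a|_L$ has finite colength at $P$, and its multiplicity there is at most $(N/G)^{n-k}$.

*Proof.* For $j>k$, take $\mu_j$ slightly smaller than $m_j$, so that $\dim\mathrm{Bs}(\mu_j)<j$. For sufficiently divisible $e$, choose general $z_n,z_{n-1},\dots,z_{k+1}\in R_e$ with $v(z_j)>e\mu_j$. They cut out a cone of dimension $k$, on which $(\ell_1,\dots,\ell_k)$ is finite. Let $\mathfrak a$ be generated by the powers $z_j^{\lceil N/(e(\mu_j-m))\rceil}$ with $N\gg0$, and apply Bézout's theorem. ∎

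**Corollary 2.4.** One has $A\ge(n-k)G_k(0)$.

*Proof.* Take $m=0$, and let $P\ne0$ lie in the cone over the centre of $v$. Then $L$ is smooth at $P$. By inversion of adjunction and the inequality of [dFEM],
$$A/N\ge\mathrm{lct}_P(\mathfrak a)\ge\mathrm{lct}_P(\mathfrak a|_L)\ge(n-k)\,\mathrm{mult}_P(\mathfrak a|_L)^{-1/(n-k)}\ge(n-k)G/N.\qquad∎$$

*Proof of Theorem 1.4.* Suppose that $v$ violates the assertion. Rescale it so that $nS-A=E$. Then $A\le n-\tau E$. Put
$$e_j=1-m_j,\qquad k_0=\Big\lceil\frac{\tau E}4\Big\rceil,\qquad \Lambda=\log\frac{8n}{\tau E}>2,\qquad B=\max_{k_0\le j\le n/2}je_j .$$
We have $k_0\le\tau E/2$ and $\sum_{k_0<j\le n}1/j\le\Lambda$. Moreover, $\log d\le c\log(1+E/c)\le\tau E/4$.

Suppose that $B\le\tau E/(24\Lambda)$. Since the $e_j$ do not increase, we have $e_j\le\tau E/(8\Lambda j)\le1/2$ for all $j>k_0$. Corollary 2.4 and the inequality $e^t\ge1+t$ give
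$$A\ge n-k_0-\log d+\sum_{j>k_0}\log(1-e_j)\ge n-\tfrac34\tau E-1>n-\tau E,$$
which is a contradiction. Hence $B>\tau E/(24\Lambda)$.

Choose $k$ attaining the maximum, so that $ke_k=B$. Since $n(S-1)\le E$, Theorem 2.2 gives
$$\frac E\varepsilon\le\frac E{e_k}+\sum_{j\le k}\frac{e_j}{e_k}+\Bigg[n-(n-k)\Big(\frac1{2^kd}\prod_{j>k}\Big(1-\frac{e_j}{e_k}\Big)\Big)^{1/(n-k)}\Bigg].$$
The first term on the right is at most $24k\Lambda/\tau$. The second is at most $k(k_0+B\Lambda)/B\le13k\Lambda$.

If $k\ge n/6$, the bracket is at most $6k$. Otherwise, $e_j/e_k\le k/j$ for $k<j\le n/2$, and $e_j/e_k\le3k/n\le1/2$ for $j>n/2$. Hence
$$-\sum_{j>k}\log\Big(1-\frac{e_j}{e_k}\Big)\le\log\binom{\lfloor n/2\rfloor}k+4k\le k\Lambda+4k .$$
Using $e^t\ge1+t$ and $\log d\le k$, we see that in both cases the bracket is at most $k\Lambda+7k$.

Thus $E\le42\varepsilon k\Lambda/\tau\le336000\,c\Lambda/\tau^2$, contrary to the hypothesis. ∎

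## 3. Quotients of syzygy bundles

Let $Y$ be a smooth projective variety of dimension $\beta$, and let $H$ be a big base point free divisor on it. Consider an exact sequence of vector bundles
$$0\to\mathcal S\to V\otimes\mathcal O_Y\to\mathcal Q=\bigoplus_{j=1}^c\mathcal O_Y(a_jH)\to0 .$$
Let $\mathcal K$ be a locally free quotient of $\mathcal S$ of rank $s\geq 1$. Put $\deg\mathcal K=c_1(\mathcal K)\cdot H^{\beta-1}/H^\beta$ and $a=\min a_j$.

**Theorem 3.1.**

1. If $sc<\beta$, then $\deg\mathcal K\ge0$.
2. If $\beta\ge16$, $s\le\beta/4$ and $a\ge8E/\beta$, then $\deg\mathcal K\ge-200E/\beta$.

For (1), take $s$ general vectors of $V$. They all lie in $\mathcal S$ along a smooth subvariety whose class is a positive multiple of $H^{sc}$. The total space of $\mathcal S^{\oplus s}$ is irreducible, so these vectors generically generate $\mathcal K$ on every component of this subvariety. Hence $\det\mathcal K$ is effective there, which proves (1).

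Now assume the hypotheses of (2). The divisor $M_0=\det\mathcal K+EH$ is the determinant of a quotient of $V\otimes\mathcal O_Y$, so it is nef. Let $M$ be the sum of $M_0$ and a small ample $\mathbb Q$-divisor.

**Lemma 3.2.** Let $Y'\subset Y$ be a general complete intersection of multiples of $M$, of dimension $p\ge\beta/2$. Put $l=p-s-1$ and
$$\sigma=\frac1{H^p\cdot Y'}\int_0^\infty\mathrm{vol}_{Y'}(H-tM)\,dt .$$
Then $(p+1)\sigma E\le1+2/l$.

*Proof.* Suppose not. Since $l\ge\beta/8\ge E/a$, there is a rational $\kappa>1$ such that
$$\kappa^s\,\frac{l+2+j}{l(p+1)\sigma}<E+ja\qquad(0\le j\le s).$$
Take $e$ large and divisible. Cut $Y'$ by $l$ general members of $|eM|$, and then by $s$ general members of $|eH|$. The last terms of this flag are smooth varieties $W_s\supset\dots\supset W_0$ with $\dim W_j=j+1$. Complete the flag by a point.

The $i$-th coordinate of the flag valuation of a section is at least its order of vanishing along the $i$-th chosen divisor. Take bases of $H^0(Y',qH)$ adapted to both filtrations. This shows that the barycentre of the Okounkov body of $H$ has its first $l$ coordinates at least $\sigma/e$, and the next $s$ at least $1/(e(p+1))$.

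Normalized valuation vectors are dense in the body [LM]. Choose a section whose vector is close to the barycentre. Its successive restrictions give effective $\mathbb Q$-divisors
$$\Gamma_j\equiv(1-h_j)H-TM\quad\text{on }W_j ,$$
where $T\ge l\sigma$ and $h_j\ge(s-j)/(p+1)$, up to arbitrarily small errors. Put $\Delta_j=\Gamma_j/T$. Then
$$\Delta_j\equiv\lambda_jH-M,\qquad \kappa^s\lambda_j<E+ja .$$
For $j\ge1$ we have $\Delta_j=t_jW_{j-1}+\Delta_j^\circ$, where $t_j\le1/(eT)$ and $\Delta_j^\circ|_{W_{j-1}}=\Delta_{j-1}$.

Let $\mathcal J_j=\mathcal J(W_j,\kappa^{s-j}\Delta_j)$ be the multiplier ideal. As $e$ is large, $\kappa^st_j\le1-1/\kappa$. Since $(W_j,W_{j-1})$ is log canonical, a convex combination of the valuative inequalities gives
$$\mathcal J(\kappa^{s-j+1}\Delta_j^\circ)\subset\mathcal J_j .$$

For a vector bundle $\mathcal F$, write $H^i_j(\mathcal F)=H^i(W_j,K_{W_j}\otimes\mathcal F\otimes\mathcal J_j)$. The adjoint ideal sequence for $W_{j-1}$ and $\kappa^{s-j+1}\Delta^\circ_j$ (see [La, §9.5]), followed by this inclusion, gives maps
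$$\partial\colon H^i_{j-1}(\mathcal F)\to H^{i+1}_j(\mathcal F).$$
They are functorial in $\mathcal F$, and they commute up to sign with coboundary maps. For $\mathcal F=\mathcal O$, they preserve the trace of a class of top degree.

Put $\mathcal T_0=\Lambda^s\mathcal S\otimes\det\mathcal K^{-1}$, which surjects onto $\mathcal O$. The Koszul complex gives exact sequences of bundles $0\to\mathcal T_j\to\mathcal C_j\to\mathcal T_{j+1}\to0$, where $\mathcal T_{s+1}=0$ and
$$\mathcal C_j=\Lambda^{s-j}V\otimes\mathrm{Sym}^j\mathcal Q\otimes\det\mathcal K^{-1}.$$
Every summand of $\mathcal C_j$ has class $(E+b)H-M_0$ with $b\ge ja$. Subtracting $\kappa^{s-j}\Delta_j$ leaves an ample class. Hence $H^1_j(\mathcal C_j)=0$ by Nadel vanishing.

Since $W_0$ is a curve, there is $\xi_0\in H^1_0(\mathcal T_0)$ whose image in $H^1(K_{W_0})$ has trace $1$. Inductively, $\xi_j\in H^1_j(\mathcal T_j)$ is the coboundary of some $\zeta_j\in H^0_j(\mathcal T_{j+1})$, and for $j<s$ we put $\xi_{j+1}=\partial\zeta_j$. Then $\partial^s\xi_0$ is, up to sign, an iterated coboundary of $\xi_s$. But $\xi_s=0$, while the image of $\partial^s\xi_0$ has non-zero trace. This is a contradiction. ∎

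*Proof of Theorem 3.1(2).* Put
$$\rho_i=\frac{M^{i+1}H^{\beta-i-1}}{M^iH^{\beta-i}},\qquad \theta_i=\frac{\rho_i}{\rho_{i+1}}-1,\qquad x_i=1-\frac{\rho_i}E .$$
The Hodge index theorem gives $\theta_i\ge0$.

Take $Y'$ of codimension $i\le\beta/2$. On a general member of $|eM|$ in $Y'$, the Khovanskii–Teissier inequality gives $\mathrm{vol}(H-tM)/\mathrm{vol}(H)\le(1-t\rho_{i+1})_+^{p-1}$. Restricting repeatedly to this member, we get, for $0\le t\le1/\rho_i$,
$$\frac{\mathrm{vol}_{Y'}(H-tM)}{H^p\cdot Y'}\ge1-p\rho_i\int_0^t(1-t'\rho_{i+1})^{p-1}dt'\ge\max\big\{1-pt\rho_i,\ (1-t\rho_i)^p-\theta_i\big\}.$$

The first bound gives $\sigma\ge1/(2p\rho_i)$. Integrating the second up to $t\rho_i=\min\{1,b/(p+1)\}$ gives $(p+1)\rho_i\sigma\ge1-e^{-b}-b\theta_i$ for every $b>0$. Hence $(p+1)\rho_i\sigma\ge1-2\sqrt{\theta_i}$. By Lemma 3.2,
$$\rho_i\ge E/4,\qquad x_i\le2\sqrt{\theta_i}+16/\beta\qquad(i\le\beta/2).$$

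Suppose that $x_0\ge32/\beta$. The $x_i$ do not decrease, so $\theta_i\ge x_i^2/16$. For $i<\lfloor\beta/2\rfloor$ this gives
$$x_{i+1}-x_i=\theta_i\rho_{i+1}/E\ge x_i^2/64,$$
so that $1/x_i-1/x_{i+1}\ge1/65$. Summing, we get $1/x_0\ge\beta/200$.

Thus $x_0\le200/\beta$ in all cases. It remains to let $M$ tend to $M_0$. ∎

## 4. Tangent spaces along a subvariety

Let $k$ and $\gamma$ be as in Theorem 2.2. Note that $c\le k/16$ and $k\ge32$.

Let $Z\subset X$ be an irreducible subvariety of dimension $k-1$, with cone $\widehat Z$. Let $V\subset\mathbb C^{n+c}$ be a general subspace of dimension $k+c$. The Jacobian matrix of the $f_j$ defines a map $\Phi(x)\colon V\to\mathbb C^c$. Since $X$ is smooth and $V$ is general, its rank can drop only in codimension $k+1$. So $\Phi(x)$ is surjective for all $x\in\widehat Z\setminus0$. Let $\mathcal S$ be its kernel bundle on $Z$, and put
$$\widehat W=\{(x,y)\in\widehat Z\times V\mid\Phi(x)y=0\}.$$

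The locus $x=0$ has dimension $k+c<2k$. Hence $\widehat W$ is irreducible and generically reduced, of dimension $2k$ and degree $d\deg Z$. Let $\mathcal A$ be its reduced coordinate ring, graded by total degree. The open set $x\ne0$ in $W=\mathrm{Proj}\,\mathcal A$ is the total space of $\mathcal S(1)$ over $Z$.

Put $\Sigma_q=\sum_{i<q}\dim\mathcal A_i$. A basis $\{g_i\}$ of $\mathcal A_q$ defines a *basis divisor* $\Sigma_q^{-1}\sum\mathrm{div}(g_i)$, whose class is $(2k+o(1))H$.

**Theorem 4.1.** For $q\gg0$, every basis divisor has log canonical threshold at least $1-0.9\gamma$ on the generic fibre of $\mathcal S(1)\to Z$.

We use a refinement of subadjunction. Call a prime divisor $F$ over a smooth variety *isolable* if, at the generic point of its centre, it is the only lc place of some effective lc pair.

**Lemma 4.2.** Let $U$ be a smooth projective variety with a morphism to a projective space, and let $H$ be the hyperplane class. Let $F$ be an isolable divisor with centre $\mathsf B$ of dimension $r\ge1$, and suppose that $U$ and $\mathsf B$ map birationally onto their images. Let $H_0\in|H|$ not contain $\mathsf B$, and let $\Pi\subset U$ be a general linear section of codimension $r$.

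Let $g'$ and $g''$ be sections of a multiple of $H$, possibly depending on $\Pi$, with $\mathrm{ord}_F(g'-g'')>\mathrm{ord}_F(g')$. Let $D'$ and $D''$ be the same positive rational multiple of their divisors, of class $\theta H$. Suppose that

- both are lc at the generic point of $\mathsf B$, with lc place $F$;
- $\mathrm{mult}_\Pi D'\ge\mu'$ and $D''\ge\mu''H_0$.

Then, on a resolution $\widetilde{\mathsf B}$ of $\mathsf B$,
$$(\theta-\mu'-\mu'')H^r\ge(K_{\widetilde{\mathsf B}}-K_U)\cdot H^{r-1}.$$

*Proof.* Cut by a general linear section of codimension $r-1$ containing $\Pi$. It is a general fibre of the projection from $\Pi$, so the hypotheses are preserved. It is also a general linear section. By adjunction, we may therefore assume that $r=1$. Then $\Pi$ is a divisor, and $\Pi\cap H_0\cap\mathsf B=\varnothing$.

Let $\Gamma$ isolate $F$, and let $0<t<1$. Then $F$ is the only lc place of $\Delta'=(1-t)D'+t\Gamma$ over the generic point of $\mathsf B$. The same holds for $\Delta''=(1-t)D''+t\Gamma$.

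Kawamata's subadjunction ([Ka], [Ko, §8.6]) gives
$$(K_U+\Delta')\cdot\mathsf B\ge\deg K_{\widetilde{\mathsf B}}+\deg\Theta ,$$
where $\Theta$ is the discriminant of the pair induced on $F$ over $\widetilde{\mathsf B}$. The discriminant is effective whenever the boundary on $U$ is effective. Adding to the boundary a divisor not containing $\mathsf B$ adds its restriction to the discriminant. Hence $\Theta\ge(1-t)\mu'\Pi|_{\widetilde{\mathsf B}}$.

The boundaries $\Delta'$ and $\Delta''$ induce the same pair on $F$, because $g'$ and $g''$ have the same leading term. So we also have $\Theta\ge(1-t)\mu''H_0|_{\widetilde{\mathsf B}}$. The two supports are disjoint, and we let $t\to0$. ∎

*Proof of Theorem 4.1.* Let $\eta$ be the least threshold of a basis divisor of $\mathcal A_q$ on the generic fibre. It is attained, since thresholds take finitely many values in a family. We may assume that $\eta<1$.

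Let $U\to W$ be a resolution which, over $x\neq0$, is the total space of $\mathcal S(1)$ on a resolution of $Z$. By tie breaking [Ko, §8.7], the threshold $\eta$ is computed by an isolable divisor $F$ whose centre $\mathsf B$ dominates $Z$. Let $s$ be the codimension of $\mathsf B$, so that $1\le s\le k$.

A basis adapted to $\mathrm{ord}_F$ maximizes the order of its basis divisor $D$ along $F$. By minimality of $\eta$, the divisor $\eta D$ is then lc on the generic fibre, with lc place $F$.

Any two filtrations of $\mathcal A_q$ induce two filtrations of $\mathrm{gr}_F\mathcal A_q$, and these have a common homogeneous adapted basis. Lift this basis once for each filtration, and let $g'$ and $g''$ be the products of the lifts. We obtain divisors $D'$ and $D''$ as in Lemma 4.2, with $\theta=\eta(2k+o(1))$.

The first filtration is by multiplicity along $\Pi$. Refine it by the leading monomial in the $r$ equations of $\Pi$. Multiplying by the $b$-th power of one equation shows that its exponent is at least $b$ for at least $\dim\mathcal A_{q-b}$ basis elements. The multiplicities therefore add up to at least $r\Sigma_q$, and we can take $\mu'=\eta r$.

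*Suppose that $s\le k/8$.* Apply Lemma 4.2 on $U$, where $r=2k-1-s$. The second filtration is by divisibility by a general linear form, so $\mu''=\eta$.

Let $\mathcal K(1)$ be the image of $\mathcal S(1)$ in the normal sheaf of $\widetilde{\mathsf B}$ modulo torsion. It has rank $s$, and after blowing up it is locally free. We get
$$\eta(s+o(1))\ge s+\deg\mathcal K .$$

A general linear section $Y$ of $\widetilde{\mathsf B}$ of dimension $\beta=k-c-s-1\ge k/2$ avoids the locus $x=0$. We have $s\le\beta/4$ and $8E/\beta\le64/\tau$, so Theorem 3.1 applies to $Y$. If $sc<\beta$, then $\deg\mathcal K\ge0$. Otherwise,
$$-\frac{\deg\mathcal K}s\le\frac{200Ec}{\beta^2}\le\frac{3200c}{\tau k}=0.8\gamma .$$
In both cases $\eta\ge1-0.8\gamma-o(1)$.

*Suppose that $s>k/8$.* The closure of a general fibre is $\mathbb P^k$, with hyperplane at infinity $H_0=\{x=0\}$. Now let the second filtration be by powers of the ideal $(x)$.

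The bigraded Hilbert polynomial of $\mathcal A$ has total degree $2k-2$, non-negative top coefficients, and degree less than $k+c$ in the $y$-degree. So the mean $y$-degree in $\mathcal A_q$ is at most $q(k+c)/(2k)+o(q)$. Hence we can take $\mu''=\eta(k-c-o(1))$.

If $s<k$, apply Lemma 4.2 on a general $\mathbb P^k$ to a component of $\mathsf B\cap\mathbb P^k$, with $r=k-s$. Its normal sheaf is a quotient of a sum of copies of $\mathcal O(1)$, so
$$\eta(s+c+o(1))\ge s .$$

The same inequality holds if $s=k$. Indeed, a small perturbation of $D''-\mu''H_0$ then has an isolated non-klt point on $\mathbb P^k$. If its degree were less than $k$, Nadel vanishing would give a non-zero section of $\mathcal O(-1)$.

Thus $\eta\ge1-8c/k-o(1)$, which completes the proof. ∎

## 5. Base loci vs discrepancies

Here we prove Theorem 2.2. Put $w=w_m$. For $\Delta=\sum c_i\,\mathrm{div}(g_i)$ with $g_i\in R$ and $c_i>0$, write $w(\Delta)=\sum c_iw(g_i)$. The functions $g_i$ need not be homogeneous.

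**Lemma 5.1.** Let $0\ne P\in\mathrm{Bs}(m)$. If $(\widehat X,\Delta)$ is lc near $P$ and $P$ is an lc centre, then $w(\Delta)\le A-Im$.

*Proof.* Decrease $\Delta$ slightly and add small multiples of general affine hyperplanes through $P$. This changes $w(\Delta)$ arbitrarily little. So we may assume that the $c_i$ are rational and that $P$ is an isolated non-klt point.

Let $\overline X$ be a resolution of the projective closure of $\widehat X$ that is an isomorphism over $\widehat X\setminus0$. Put $\Gamma=\sum c_i\,\mathrm{div}_{\overline X}(g_i)-tH_\infty$ with $t>0$ rational. Since $-\Gamma$ is nef and big, $H^1(K_{\overline X}\otimes\mathcal J(\Gamma))=0$. Hence there is a rational top form that is regular and non-zero at $P$, and lies in $K_{\overline X}\otimes\mathcal J(\Gamma)$ away from $P$.

Write this form as $z\omega$, where $\omega$ is the residue form on $\widehat X$, which has degree $I$. By normality, $z\in R$. The log discrepancy of $w$ with respect to $\omega$ is $A-Im$, so
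$$w(z)+A-Im\ge w(\Delta)-t\,w(H_\infty).$$
Since $z(P)\ne0$ and $P\in\mathrm{Bs}(m)$, we have $w(z)\le0$. Now let $t\to0$. ∎

We construct a divisor to which this lemma applies. Fix

- an irreducible cone $\widehat Z\subset\mathrm{Bs}(m)$ of dimension $k$;
- numbers $\mu_j$ slightly smaller than $m_j$, for $j\le k$;
- data $G,N,\mathfrak a$ as in Lemma 2.3 (if $G_k(m)=0$, put $G=0$ and omit $\mathfrak a$).

Then choose general linear forms $\ell_1,\dots,\ell_{n-k}$, and let $V$ be their common kernel. For general $P\in\widehat Z$, put
$$L_j=\{\ell_1=\ell_1(P),\dots,\ell_j=\ell_j(P)\}\subset\widehat X .$$
These varieties are smooth at $P$.

**Lemma 5.2.** Let $1\le j\le k$, and let $h$ be an affine linear function. There is $g\in R$ such that $g=h^e$ on $L_{j-1}$ and $w(g)\ge-e(m-\mu_j)-O(1)$ as $e\to\infty$.

*Proof.* We have $\dim\mathrm{Bs}(\mu_j)<j$. So $R$ is finite over the subring generated by $\ell_1,\dots,\ell_{j-1}$ and finitely many forms $z$ with $v(z)>\mu_j\deg z$. Express the homogeneous parts of $h^e$ through fixed homogeneous module generators, and replace every $\ell_i$ by the constant $\ell_i(P)$. ∎

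**Lemma 5.3.** For general $P\in\widehat Z$, there are divisors $D$ with $w(D)\ge n(S-m)-o(1)$ that have the following properties near $P$.

1. Successively subtracting $L_j$ and restricting to it, one finds that each $L_j$ occurs with coefficient $1$, for $1\le j\le n-k$.
2. The tangent cone $D^*$ of the resulting divisor on $L_{n-k}$ is such that $(\mathbb A^k,(1-\gamma)D^*)$ is lc.

*Proof.* View $\mathcal R=\mathbb C[\widehat Z]\otimes R$ as a ring of functions of $(x,x')$, graded by total degree and filtered by $w$ on the second factor. The mean value of $w$ on $\mathcal R_q$ is
$$q\,n(S-m)/(n+k)+o(q).$$

Let $x$ be the generic point of $\widehat Z$. Put $y=x'-x$ and $y_j=\ell_j(y)$. Given $g\in\mathcal R$, work in the local ring at $x'=x$. Divide $g$ by the highest possible power of $y_1$ and set $y_1=0$. Do the same with $y_2,\dots,y_{n-k}$, and then take the form of lowest degree. This defines a leading term $y^\alpha\phi$, where $\phi$ is a form on $\ker\Phi(x)$.

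The graded space of leading terms of $\mathcal R_q$ contains the degree $q$ part $\mathcal B_q$ of the ring
$$\mathcal B=\mathcal A[y_1,\dots,y_{n-k}],$$
with $\mathcal A$ as in Section 4. Both $\mathcal R$ and $\mathcal B$ have dimension $n+k$ and degree $d\deg Z$. Hence $\dim\mathcal B_q/\dim\mathcal R_q\to1$.

Choose a basis of $\mathcal B_q$ consisting of leading terms and adapted to the filtration induced by $w$. Lift it to elements $g_i\in\mathcal R_q$ with the same values of $w$. Put
$$\Sigma=\sum_{i<q}\dim\mathcal B_i,\qquad D=\frac1\Sigma\sum_i\mathrm{div}\,g_i(P,\cdot).$$
The values of $w$ on $\mathcal R_q$ are $O(q)$, and $q\dim\mathcal B_q/\Sigma\to n+k$. This gives the bound for $w(D)$ as $q\to\infty$.

The exponents of each $y_j$ add up to $\Sigma$, which proves (1).

The divisor $D^*$ is a convex combination of basis divisors of the spaces $\mathcal A_{q-|\alpha|}$, restricted to a general fibre. Those of bounded degree have total weight tending to zero. So (2) follows from Theorem 4.1. ∎

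Put $L=L_k$ and $n'=n-k$. Let $D_L$ be the divisor obtained on $L$ after the first $k$ steps of Lemma 5.3(1).

**Lemma 5.4.** The pair $(L,(1-\varepsilon)D_L)$ is klt at $P$. Its normalized volume at $P$ is at least $2^{-k}(\varepsilon n')^{n'}$.

*Proof.* Give $y_{k+1},\dots,y_{n-k}$ large and rapidly decreasing weights, and give the remaining $k$ local coordinates weight $1$. The pair degenerates to
$$\Big(\mathbb A^{n'-k}\times\mathbb A^k,\ (1-\varepsilon)\Big(\sum\{y_j=0\}+D^*\Big)\Big).$$
This pair is klt, since $1-\varepsilon=(1-\gamma)^2$. By semicontinuity [BL], it suffices to bound its normalized volume.

By uniqueness [XZ], the minimizing valuation $u$ is invariant under the torus of the first factor. So it is given by weights $\sigma_j>0$ and a valuation $u'$ centred at $0\in\mathbb A^k$. Its log discrepancy is at least $\varepsilon\sum\sigma_j+\gamma A(u')$. By [dFEM],
$$\mathrm{vol}(u)=\frac{\mathrm{vol}(u')}{\prod\sigma_j}\ge\frac{k^k}{A(u')^k\prod\sigma_j}.$$
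The inequality of arithmetic and geometric means bounds the normalized volume below by $(n')^{n'}\varepsilon^{n'-k}\gamma^k$. Finally, $\gamma\ge\varepsilon/2$. ∎

*Proof of Theorem 2.2.* For an ideal of finite colength, $\mathrm{lct}^{n'}\cdot\mathrm{mult}$ is at least the normalized volume [Liu]. By Lemmas 2.3 and 5.4, the threshold of $\mathfrak a|_L$ for the pair $(L,(1-\varepsilon)D_L)$ is at least $\varepsilon n'2^{-k/n'}G/N$.

Averaging general linear combinations of the generators of $\mathfrak a$, we get a divisor $\Delta_1$ such that $(L,(1-\varepsilon)D_L+\Delta_1|_L)$ is klt at $P$ and
$$w(\Delta_1)\ge\varepsilon n'2^{-k/n'}G-o(1).$$

Next add many general affine hyperplanes through $P$, with small coefficients, until $P$ becomes an lc centre of an lc pair on $L$. Their total coefficient is at most $n'$. By Lemma 5.2 with $j=k$, this divisor on $L$ is the restriction of a divisor $\Delta_2$ with
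$$w(\Delta_2)\ge-n'(m-\mu_k)-o(1).$$

For every $j\le k$, the same lemma gives a divisor $\Gamma_j$ with $\Gamma_j|_{L_{j-1}}=L_j$ and $w(\Gamma_j)\ge-(m-\mu_j)-o(1)$. Put
$$\Delta=(1-\varepsilon)D+\varepsilon\sum_{j\le k}\Gamma_j+\Delta_1+\Delta_2 .$$

In the successive restrictions of $\Delta$, each of $L_1,\dots,L_k$ has coefficient exactly $1$. By inversion of adjunction, $(\widehat X,\Delta)$ is lc near $P$, and $P$ is an lc centre. Lemma 5.1 gives $w(\Delta)\le A-Im$. Letting the errors tend to zero, and then letting $\mu_j\to m_j$ and $G\to G_k(m)$, we obtain Theorem 2.2. ∎

## References

- [AGP] C. Arezzo, A. Ghigi, G. P. Pirola, *Symmetries, quotients and Kähler–Einstein metrics*, J. Reine Angew. Math. (2006).
- [AZ1] H. Abban, Z. Zhuang, *K-stability of Fano varieties via admissible flags*, arXiv:2003.13788.
- [AZ2] H. Abban, Z. Zhuang, *Seshadri constants and K-stability of Fano manifolds*, arXiv:2101.09246.
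- [BJ] H. Blum, M. Jonsson, *Thresholds, valuations, and K-stability*, Adv. Math. (2020).
- [BL] H. Blum, Y. Liu, *The normalized volume of a singularity is lower semicontinuous*, J. Eur. Math. Soc. (2021).
- [BR] P. Brückmann, H.-G. Rackwitz, *T-symmetrical tensor forms on complete intersections*, Math. Ann. (1990).
- [CDG] L. Campo, K. DeVleming, T. Duarte Guerreiro, *K-stability of complete intersections*, arXiv:2608.09293.
- [CDS] X. Chen, S. Donaldson, S. Sun, *Kähler–Einstein metrics on Fano manifolds I–III*, J. Amer. Math. Soc. (2015).
- [CS] I. Cheltsov, C. Shramov, *Del Pezzo zoo*, arXiv preprint (2009).
- [dFEM] T. de Fernex, L. Ein, M. Mustață, *Multiplicities and log canonical threshold*, J. Algebraic Geom. (2004).
- [FO] K. Fujita, Y. Odaka, *On the K-stability of Fano varieties and anticanonical divisors*, Tohoku Math. J. (2018).
- [Fu1] K. Fujita, *A valuative criterion for uniform K-stability of ℚ-Fano varieties*, J. Reine Angew. Math. (2019).
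- [Fu2] K. Fujita, *K-stability of Fano manifolds with not small alpha invariants*, arXiv:1606.08261.
- [Hu] Y. Hu, *K-stability of a class of smooth Fano complete intersections*, arXiv:2610.03311.
- [Ka] Y. Kawamata, *Subadjunction of log canonical divisors II*, Amer. J. Math. (1998).
- [Ko] J. Kollár, *Kodaira's canonical bundle formula and adjunction*, in *Flips for 3-folds and 4-folds*, Oxford (2007).
- [La] R. Lazarsfeld, *Positivity in algebraic geometry II*, Springer (2004).
- [Li] C. Li, *K-semistability is equivariant volume minimization*, Duke Math. J. (2017).
- [Liu] Y. Liu, *The volume of singular Kähler–Einstein Fano varieties*, Compos. Math. (2018).
- [LM] R. Lazarsfeld, M. Mustață, *Convex bodies associated to linear series*, Ann. Sci. Éc. Norm. Supér. (2009).
- [LX] K. Liu, H. Xu, *Kähler–Einstein metrics on quartic hypersurfaces*, arXiv:2611.38927.
- [Ti] G. Tian, *K-stability and Kähler–Einstein metrics*, Comm. Pure Appl. Math. (2015).
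- [XZ] C. Xu, Z. Zhuang, *Uniqueness of the minimizer of the normalized volume function*, Camb. J. Math. (2021).
- [Zg] S. Zhang, *Positive line bundles on arithmetic varieties*, J. Amer. Math. Soc. (1995).
- [Zh] Z. Zhuang, *Birational superrigidity and K-stability of Fano complete intersections of index 1*, Duke Math. J. (2020).
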